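\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\simq}{\sim_{\Q}}
\newcommand{\eps}{\epsilon}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
\title[Frobenius roots and boundedness for threefolds]{Frobenius roots and boundedness for threefolds of Fano type}
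\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We give a short proof of two theorems of Jiang and Liu: complements on threefolds of Fano type are bounded in large characteristic, and $\eps$-log canonical weak log Fano threefolds are arithmetically bounded. We obtain the second theorem in every characteristic $p>5$. The main tool is an elementary bound for the poles of the Frobenius roots of a section. It controls the anticanonical volume without any use of complements. Exceptional complements then follow from boundedness.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Acknowledgement}
In large characteristic, the two theorems below are Theorems~1.1 and~1.2 of Jiang \cite{J}. He credits boundedness and the exceptional weak Fano case to Liu \cite{Liu}, whose series we know only through that account. We assume no result of either work, but we adapt these arguments from \cite{J}:
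\begin{itemize}
\item the filtration along a plt surface, which goes back to \cite{HW,BK};
\item the use of connectedness for curves and pencils, and Step~4 of Lemma~\ref{lem:pencil};
\item the Lipschitz and Dirichlet estimates in Proposition~\ref{pr:lct};
\item the use of Frobenius to produce sections in a fixed degree;
\item the specialization of Mori chambers.
\end{itemize}
The reduction to Picard number one, and the use of a complement to make a valuation toroidal, are due to Birkar \cite{Bcomp,Bbab}. Lemmas~\ref{lem:model} and~\ref{lem:round} follow methods of \cite{HMX}; see also \cite{Sato}. Lemma~\ref{lem:roots} is a projective form of the fact that Jacobians are test elements, due to Hochster and Huneke after \cite{LS}. The roots are those of \cite{BMS}. Lemma~\ref{lem:prop} is modelled on the differentiation arguments of \cite{EKL,HwK,AI}, and Corollary~\ref{cor:roots}(3) on \cite{MS}.

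\paragraph{\textbf{Disclosure of AI usage}}
This paper was written by an AI system.

\medskip
The space $\PP(1,1,1,m)$ has anticanonical volume $(m+3)^3/m$, so these Fano threefolds lie in no single family. Over the vertex there is a divisor of log discrepancy $3/m$. Yet on each of them the four coordinate planes form a log canonical member of $|-K|$. The example suggests two statements. A lower bound on log discrepancies should force boundedness. Even without such a bound, some fixed $|-nK|$ should contain a member with controlled singularities.

\subsection{Main results}
The ground field $k$ is algebraically closed of characteristic $p$. A normal projective variety $X$ is \emph{of Fano type} if $(X,\Theta)$ is klt with $-(K_X+\Theta)$ ample for some $\Theta\ge0$. For finite $R\subset[0,1]\cap\Q$ put
\[
\Phi(R)=\{0,1\}\cup\{1-r/j\mid r\in R,\ j\in\Z_{>0}\}.
\]
A \emph{completion} of $(X,B)$ is a rational divisor $\Psi\ge B$ with $K_X+\Psi\simq0$. The pair is \emph{exceptional} if all its completions are klt. A \emph{monotonic $n$-complement} is an lc completion $B^+$ with $n(K_X+B^+)\sim0$. Then $nB^+\ge\ceil{nB}$, which implies the usual inequality $nB^+\ge n\floor B+\floor{(n+1)\{B\}}$.

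\begin{theorem}[Boundedness of complements]\label{th:comp}
Given $R$, there are integers $n(R)>0$ and $p_0(R)>5$ for which the following holds when $p>p_0(R)$. Let $(X,B)$ be a projective lc threefold pair with $X$ of Fano type, coefficients in $\Phi(R)$, and $-(K_X+B)$ nef. Then $(X,B)$ has a monotonic $n(R)$-complement, which is klt if $(X,B)$ is exceptional.
\end{theorem}

\begin{theorem}[Boundedness of weak log Fano threefolds]\label{th:bab}
For each $0<\eps\le1$ there is a projective morphism $\mathcal X_\eps\to S_\eps$ of schemes of finite type over $\Z[1/30]$ with the following property. Let $p>5$, and let $X$ be a normal projective threefold over $k$. Suppose that $(X,C)$ is $\eps$-lc and $-(K_X+C)$ is nef and big for some effective real divisor $C$ with $K_X+C$ $\R$-Cartier. Then $X$ is the fibre over a $k$-point of $S_\eps$.
\end{theorem}

In \cite{J} the second theorem holds above an unspecified absolute characteristic. That paper also has a third theorem, on Kawamata--Viehweg vanishing, which it deduces from these two by further arguments. We do not reprove the vanishing theorem.

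Our inputs are listed in Subsection~\ref{s:inputs}. Like \cite{J}, we use the earlier paper \cite{Fib} for complements on surfaces and on fibred threefolds. The fibred case is needed only for Theorem~\ref{th:comp}, and it is the only source of $p_0(R)$.

\paragraph{\textbf{Outline of the proofs}}
In \cite{J} the exceptional complements come before boundedness. We reverse this order.

Section~\ref{s:nonex} lifts complements from a plt surface. We continue the filtration by that surface until the divisor is strictly negative on a Mori fibre. A single argument then covers curve and surface bases.

Section~\ref{s:volume} is the centre of the paper. Let $L=-K_X$, and let $d$ be the least degree in which $|dL|$ gives separating coordinates. Frobenius roots show that high multiplicity at a point spreads along curves of small degree. If $\vol(dL)$ is large, this produces a fibration in curves or a pencil of small degree. Connectedness and adjunction then bound $\vol(dL)$. No step needs $p$ to be large.

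Section~\ref{s:bab} bounds log canonical thresholds on a bounded birational model. The same roots then exhibit $X$ as the ample model of a bounded klt pair. Section~\ref{s:comp} deduces Theorem~\ref{th:comp}.

This route avoids the gluing of residues, the cyclic covers, the foliations and the local Riemann--Roch computations in \cite{J}.

\section{Preliminaries}\label{s:prelim}
Unless stated otherwise, $p>5$, varieties are normal and projective, and divisors have rational coefficients. Weil divisors are integral.

\subsection{Divisors, singularities and birational models}
We identify a prime divisor over $X$ with its valuation $v$ and write $a_{X,B}(v)$ for its log discrepancy. The \emph{trace} $D_W$ of a $\Q$-Cartier divisor $D$ on a birational model $W$ is obtained by pulling back to a common resolution and pushing forward. If $D$ is nef and $W$ is $\Q$-factorial, the negativity lemma gives $v(D_W)\ge v(D)$ for all $v$.

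A completion keeps its discrepancies and its index under a birational contraction. If $X\dashrightarrow X'$ is an MMP for $-(K_X+B)$, negativity shows that completions and complements of $(X',B')$ pull back crepantly to completions and complements of $(X,B)$.

Let $W$ be smooth, let $\Sigma$ be a reduced SNC divisor, and let $\Lambda\le(1-\eps)\Sigma$. Then $a_{W,\Lambda}\ge\eps a_W$. For $D\ge0$ the log canonical threshold at $w$ is at least $1/\mult_wD$. Hence
\begin{equation}\label{eq:mult}
\mult_wD<\eps\quad\Longrightarrow\quad(W,\Lambda+D)\text{ is sub-klt near }w.
\end{equation}
The lc places of $(W,\Sigma)$ are the monomial valuations along its strata. Also $a_{W,\Lambda}(v)\ge a_{W,\Sigma}(v)+\eps v(\Sigma)$, where $a_{W,\Sigma}(v)$ is a nonnegative integer. If $v$ is exceptional over $W$, then $a_W(v)\ge2$, and so
\begin{equation}\label{eq:toroidal}
a_{W,\Lambda}(v)\le1\quad\Longrightarrow\quad v\text{ is monomial and }v(\Sigma)\le1/\eps.
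\end{equation}
Finitely many blowups of strata extract all these valuations.

\subsection{Results from the literature}\label{s:inputs}
\begin{enumerate}[label=(\Alph*),leftmargin=*]
\item\label{i:mmp} \emph{Minimal models} \cite{CP,Bpos,BW}. Threefolds have log resolutions, and lc pairs have $\Q$-factorial dlt modifications. For a klt pair, any finite set of exceptional primes of log discrepancy at most one is extracted by a $\Q$-factorial model. Its negative extremal rays have length at most $6$. It has a minimal model over any birational base, and an ample model if its log divisor is big.

If $Y$ is $\Q$-factorial and of Fano type over $Z$, every MMP over $Z$ terminates, the relative nef cone is rational polyhedral, and nef divisors are semiample over $Z$. For $Z$ a point, $Y$ is a Mori dream space. Fano type is preserved by birational contractions, and by extracting primes of log discrepancy less than one for an lc completion.

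We also use these facts in characteristic zero \cite{BCHM}, and the surface MMP over any field \cite{Tsurf}.

\item\label{i:gen} \emph{General members} \cite[Theorem~1]{Tan}. If $(X,B)$ is lc and $D$ is semiample, there is an effective $D'\simq D$ with $(X,B+2D')$ lc. We call $D'$ \emph{general}. Adding it lowers each log discrepancy by at most half.

\item\label{i:conn} \emph{Connectedness} \cite[Lemma~3.4]{FW}, \cite[Theorem~1.2]{NT}. Let $(X,\Delta)$ be a threefold pair with $\Delta\ge0$, and let $W\to X$ be birational. The non-klt locus of the crepant subpair on $W$ meets each fibre in a connected set. If $-(K_X+\Delta)$ is ample, the non-klt locus on $X$ is connected, and hence so is that on $W$.

\item\label{i:kv} \emph{Surface vanishing} \cite[Theorem~1.1]{ABL}. Let $S$ be a surface of Fano type, $(S,C)$ klt, and $G$ a Weil divisor with $G-K_S-C$ ample. Then $H^i(S,G)=0$ for $i>0$.

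\item\label{i:gr} \emph{Birational vanishing} \cite[Theorem~3 and Claim~10]{BK}. Let $(Y,C)$ be a klt threefold pair and $L$ a Weil divisor with $A=L-K_Y-C$ $\Q$-Cartier. For a log resolution $u:U\to Y$ we have $Ru_*\cO_U(K_U+\ceil{u^*A})=\cO_Y(L)$. Thus two such triples $(Y,C,L)$ over $Z$ give the same direct images on $Z$ when their divisors $A$ have a common pullback.

\item\label{i:res} \emph{Restriction} \cite[Lemma~5 and Theorem~19]{BK}. Let $(Y,S)$ be a $\Q$-factorial plt threefold pair with $S$ prime. Then $S$ is normal. For a Weil divisor $L$ not containing $S$,
\[
\cO_Y(L)/\cO_Y(L-S)=\cO_S(\floor{L|_S}),\qquad \{L|_S\}\le\Diff_S(0).
\]
Adjunction takes coefficients in $\Phi(R)$ to coefficients in $\Phi(R')$, for a finite set $R'$ depending only on $R$ \cite[Section~4]{Bpos}.

\item\label{i:dp} \emph{Del Pezzo surfaces} \cite[Theorems~5.6, 5.12 and Corollary~5.8]{BM}. There is $r=r(\eps)\ge2$ such that every $\eps$-lc del Pezzo surface $G$ over a field of characteristic $p>5$ has $rK_G$ Cartier and $K_G^2\le r$ over $H^0(\cO_G)$. Intersecting with $rK_G$ gives a consequence that also holds on curves: if $-K_G\equiv\beta E+E'$ with $E$ prime and $E'\ge0$, then $\beta\le r^2$.

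\item\label{i:comp} \emph{Complements} \cite[Corollary~3.26 and Theorem~1.1]{Fib}. The analogue of Theorem~\ref{th:comp} for surfaces holds for all $p>5$. Theorem~\ref{th:comp} itself holds if $K_X+B\sim_{\Q,Z}0$ for a contraction onto a curve or surface $Z$.

\item\label{i:acc} \emph{ACC.} For a DCC set $I$ there is $\eta_0>0$, independent of $p>5$, with the following properties for boundaries $T$ with coefficients in $I$.
\begin{enumerate}[label=(\arabic*)]
\item On a $\Q$-factorial klt threefold, if $(1-\eta_0)T$ is lc, then so is $T$.
\item For a projective lc pair $(G,T)$ of dimension at most two over a field, $(1-\eta_0)T\le T'\le T$ and $K_G+T'\equiv0$ imply $T'=T$.
\item For an lc surface $(G,T)$ over $k$ with $K_G+T$ ample, $(K_G+T)^2\ge\eta_0$.
\end{enumerate}
The first two are the usual reformulations of \cite[Theorems~1.5 and~1.4]{Wal}. The third is in \cite{AM}.

\item\label{i:pic} \emph{Picard groups} \cite[Theorem~4.8 and Proposition~4.11]{GNT}, \cite[Theorem~1.2]{GJ}. A resolution of a threefold of Fano type is rationally chain connected. Its Picard group is finitely generated, $b_1=0$, and $b_2=\rho$. This also holds in characteristic zero.
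\end{enumerate}

\subsection{Limits of bounded sequences}
Let $k_i$ be algebraically closed fields of characteristics greater than five. Fix a nonprincipal ultrafilter, and let ``almost all $i$'' refer to it. The ultraproduct $k_\infty$ is algebraically closed, of characteristic zero or greater than five.

Integral subvarieties of $\PP^N$ of bounded degree occur in one family of finite type over $\Z$ \cite{Kle}. A sequence of them over the $k_i$ therefore defines a variety over $k_\infty$, its \emph{limit}.

Conversely, a finite diagram of varieties and divisors over $k_\infty$ is defined over a finitely generated subring $\mathcal R$. The inclusion of $\mathcal R$ lifts to maps $\mathcal R\to k_i$, and each dense open subset of $\Spec\mathcal R$ contains almost all the resulting points. So the diagram \emph{spreads} to almost all $k_i$. Normality, normal crossings, ampleness, dimensions of images, intersection numbers and $h^0$ of a given divisor are preserved.

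\section{Non-exceptional complements}\label{s:nonex}

\subsection{Plt centres}
A \emph{plt Fano pair over $Z$} is a $\Q$-factorial plt threefold pair $(Y,\Gamma)$ with $-(K_Y+\Gamma)$ ample over $Z$ and with prime floor $S$, its \emph{centre}. Then $Y$ is of Fano type over $Z$.

\begin{lemma}\label{lem:persist}
Let $(Y,\Gamma)$ be such a pair. Let $Y\dashrightarrow Y'$ be a birational contraction over $Z$ that does not contract $S$, with $Y'$ $\Q$-factorial. There is a plt boundary $\Omega\ge\Gamma$ with floor $S$ and $K_Y+\Omega\sim_{\Q,Z}0$, whose pushforward is crepant and plt. The pushforward of $\Gamma$ is dominated by the boundary of a plt Fano pair with the same centre.
\end{lemma}
\begin{proof}
Take an effective ample divisor $G'$ on $Y'$ not containing $S$, with strict transform $G$. For small $\eta>0$ the pair $(Y,\Gamma+\eta G)$ is plt Fano. Add a general member to obtain $\Omega$. Its pushforward $\Omega'$ is crepant, and it is plt because $S$ survives. The required boundary is $\Omega'-\eta G'$.
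\end{proof}

\begin{lemma}\label{lem:centre}
Let $X$ be a $\Q$-factorial klt threefold. Let $(X,\Psi)$ be lc but not klt, with $-(K_X+\Psi)$ ample over $Z$, and let $h:(Y,\Psi_Y)\to(X,\Psi)$ be a dlt modification. There are plt Fano pairs $(Y,\Gamma)$ over $Z$ with $\Gamma\le\Psi_Y$ arbitrarily close to $\Psi_Y$.
\end{lemma}
\begin{proof}
Since $X$ is $\Q$-factorial, there is $G\ge0$ with support $\floor{\Psi_Y}$ and $-G$ ample over $X$. Choose its coefficients general. As $X$ is klt, $h^*\Psi$ contains every component of $\floor{\Psi_Y}$. So for one $\lambda>0$ the divisor $\lambda h^*\Psi-G$ is effective and omits exactly one of these components. It is ample over $X$. Take $\Gamma=\Psi_Y-\eta(\lambda h^*\Psi-G)$ for small $\eta>0$.
\end{proof}

\subsection{Vanishing and lifting}

\begin{proposition}\label{pr:van}
Let $f:Y\to Z$ be a contraction, and let $(Y,\Gamma)$ be a plt Fano pair over $Z$ whose centre $S$ maps to a point $z$. Let $L$ be a Weil divisor such that $H=L+\Theta$ is nef over $Z$ for some $0\le\Theta\le\Gamma$. Then $R^1f_*\cO_Y(L)$ vanishes at $z$.
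\end{proposition}
\begin{proof}
Let $\theta$ be the coefficient of $S$ in $\Theta$. We change the data by three moves.

(a) Suppose $\theta=0$. By \ref{i:res}, the quotient of $\cO_Y(L)$ by $\cO_Y(L-S)$ is $\cO_S(G)$, with $G\simq L|_S-\delta$ and $0\le\delta\le\Diff_S(0)$. The boundary $C=\Diff_S(\Gamma-S)-\Theta|_S-\delta$ is effective and klt. Moreover $G-K_S-C\simq(H-K_Y-\Gamma)|_S$ is ample. By \ref{i:kv}, $R^1f_*\cO_Y(L-S)$ surjects onto $R^1f_*\cO_Y(L)$. Replace $(L,\Theta)$ by $(L-S,\Theta+S)$.

(b) Suppose $\theta>0$ and $H-tS$ is nef over $Z$ for some $t>0$. Take the largest such $t\le\theta$ and replace $\Theta$ by $\Theta-tS$.

(c) Otherwise $\theta>0$, and some extremal ray $\ell$ over $Z$ has $H\cdot\ell=0<S\cdot\ell$. If $\ell$ is of fibre type, stop. If not, perform the contraction or flip. It does not contract $S$. Take $\Omega$ from Lemma~\ref{lem:persist}. On both models $\Omega-\Theta$ is effective and klt, and the two divisors $H-K-\Omega$ have a common pullback. By \ref{i:gr} the direct images of $\cO(L)$ are unchanged. Lemma~\ref{lem:persist} also provides the new $\Gamma$.

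Move (c) is a step of a $(-S)$-MMP, so it occurs finitely often. Either we stop, or (a) and (b) eventually alternate forever. In the latter case $-S$ is nef over $Z$.

\emph{Suppose $\dim Z>0$.} A divisor over a point cannot be positive on a ray of fibre type, so we never stop. Then $-S$ is nef over $Z$, and the connected fibre over $z$ has support $S$. Given $m$, we have $\cO_Y(L-jS)\subset\fm_z^m\cO_Y(L)$ for large divisible $j$. Hence $R^1f_*(\fm_z^m\cO_Y(L))\to R^1f_*\cO_Y(L)$ is surjective for all $m$. The theorem on formal functions gives the vanishing.

\emph{Suppose $Z$ is a point.} Now $-S$ is never nef, so we stop at a Mori fibre space $g:Y\to V$ with $\theta>0$. Effective divisors are nonnegative on its ray. Thus $-L\equiv_V\Theta$ and $L-K_Y\equiv_V-(K_Y+\Theta)$ are both ample over $V$.

If $V$ is a point, each $L-jS$ with $j\ge0$ is anti-ample. For its quotient $\cO_S(G)$, apply \ref{i:kv} to $K_S-G$ with boundary $\delta$. Duality gives $H^1(S,G)=0$. Hence $H^1(Y,L-jS)$ surjects onto $H^1(Y,L)$. The first group vanishes for large divisible $j$ by the Enriques--Severi--Zariski lemma.

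If $\dim V>0$, then $g_*\cO_Y(L)=0$. It suffices to show that $R^1g_*\cO_Y(L)$ vanishes at each closed point $z\in V$. Take a general $\Theta_0\sim_{\Q,V}-L$ and put $H_0=L+\Theta_0$. For small $\eta>0$ the pair $(Y,(1+\eta)\Theta_0)$ is klt and log Fano over $V$. Let $t$ be the threshold of $\fm_z$ for this pair. Applying \ref{i:gen} on a log resolution of $\fm_z$, we represent $\fm_z^t$ by an effective $P\sim_{\Q,V}0$. Then $\Psi=(1+\eta)\Theta_0+P$ is lc, not klt, and has all its lc centres over $z$.

Apply Lemma~\ref{lem:centre} to get $h:Y'\to Y$ and $\Gamma'$. Put $L'=\floor{h^*H_0}$ and $\Theta'=\{h^*H_0\}$. On its support, $\Theta'$ is strictly smaller than $\Psi_{Y'}$, so we may assume $\Theta'\le\Gamma'$. The case already proved gives the vanishing for $L'$ at $z$. To compare $L'$ with $L$, use \ref{i:gr} with $A=H_0-K_Y-(1-\lambda)\Psi$ for small $\lambda>0$. The two klt boundaries are $(1-\lambda)\Psi-\Theta_0$ and the crepant pullback of $(1-\lambda)\Psi$ minus $\Theta'$.
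\end{proof}

\begin{theorem}\label{th:lift}
For each finite $I\subset[0,1]\cap\Q$ there is $n>0$ with the following property for all $p>5$. Let $X$ be a $\Q$-factorial threefold of Fano type. Let $(X,B)$ be lc but not klt, with $-(K_X+B)$ nef and big, and let $0\le T\le B$ have coefficients in $I$. Then $(X,T)$ has a monotonic $n$-complement that shares an lc place with $(X,B)$.
\end{theorem}
\begin{proof}
Let $B+P_0$ be a general completion. By bigness there is a completion $B+P_1$ in which $P_1$ contains an lc centre of $B$. Then $B+(1-\kappa)P_0+\kappa P_1$ is not lc for $0<\kappa\le 1$. Let $\Psi$ be the first non-klt boundary on the segment from a fixed klt log Fano boundary to this one. It is lc, and $-(K_X+\Psi)$ is ample. As $\kappa\to0$, it tends to $B+P_0$. Comparing coefficients on one log resolution, we see that for small $\kappa$ every lc place of $\Psi$ is an lc place of $B$.

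Lemma~\ref{lem:centre} gives a plt Fano pair $(Y,\Gamma)$ with centre $S$. Give $S$ and the exceptional primes coefficient one in $T$. The crepant pullback of $B+P_0$ is an lc completion of this new $T$. So $-(K_Y+T)$ has an effective representative not containing $S$, and its MMP ends with a nef divisor without contracting $S$. By Lemma~\ref{lem:persist} we may assume that $-(K_Y+T)$ is nef. It suffices to complement $(Y,T)$.

Choose $K_Y$ with coefficient $-1$ along $S$, and write $(K_Y+T)|_S=K_S+T_S$. The surface $S$ is of Fano type. By \ref{i:res} and \ref{i:comp}, there is a monotonic complement with $n(K_S+T_S^+)=\divi(\bar u)$, where $n$ depends only on $I$ and clears its denominators. Thus $\bar u$ is a section of $\floor{D|_S}$ for the nef Weil divisor $D=-n(K_Y+T)$. Proposition~\ref{pr:van} with $\Theta=S$ gives $H^1(Y,D-S)=0$. So $\bar u$ lifts to a section $u$ of $D$.

Put $T^+=T+(\divi(u)+D)/n$. Then $n(K_Y+T^+)=\divi(u)$, and the different of $T^+$ is $T_S^+$. For $0<c<1$, the boundary $cT^++(1-c)\Gamma$ has klt different and ample negative log divisor. On a log resolution, the transform of $S$ is therefore a connected component of the non-klt locus. By \ref{i:conn} it is the whole locus. Letting $c\to1$ shows that $T^+$ is lc.
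\end{proof}

\section{Anticanonical volume and birationality}\label{s:volume}

\subsection{Frobenius roots}
Let $X$ be a klt Fano threefold and $L=-K_X$. Let $d$ be the least positive integer for which there are $H\in|dL|$ and $t_1,t_2,t_3\in H^0(X,H)$ with $\omega=dt_1\wedge dt_2\wedge dt_3\ne0$. Put
\[
J=\divi(\omega)+4H\sim(4d-1)L.
\]
This Jacobian divisor is effective. Indeed, if $s_0$ is a local equation of $H$ and $s_j=s_0t_j$, then $s_0^4\omega$ is the alternating sum of the regular forms $s_j\bigwedge_{i\ne j}ds_i$.

Let $U$ be the smooth locus minus the support of $H+J$. The $t_j$ are \'etale coordinates on $U$. For $q=p^e$, each $f\in k(X)$ has a unique expansion
\[
f=\sum_{\alpha\in\{0,\dots,q-1\}^3}f_\alpha^{\,q}\,t^\alpha.
\]
We call the $f_\alpha$ the \emph{roots} of $f$.

\begin{lemma}\label{lem:roots}
If $D$ is a Weil divisor and $f\in H^0(X,qD)$, then $f_\alpha\in H^0(X,D+J)$. If $f$ is regular at $x\in U$, then $\ord_xf_\alpha>\ord_x(f)/q-3$. For a prime divisor $S$ meeting $U$, we have $\ord_Sf_\alpha>\ord_S(f)/q-1$.
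\end{lemma}
\begin{proof}
The trace of the $e$th Frobenius satisfies
\[
f_\alpha\,\omega=\Tr\bigl(f\,t^{(q-1,q-1,q-1)-\alpha}\,\omega\bigr).
\]
The form in parentheses has poles at most $qD+3(q-1)H+4H\le q(D+4H)$. So its trace has poles at most $D+4H$, which is the first assertion.

The map $f\mapsto f_\alpha$ preserves local rings on $U$ and commutes with extracting $q$th powers. A monomial of degree $N$ in three local parameters is divisible by the $q$th power of a monomial of degree at least $(N-3q+3)/q$. The same count with one parameter gives the last assertion.
\end{proof}

\begin{corollary}\label{cor:roots}
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The system $|H+J|$ is birational.
\item For each $m\ge1$ and each prime $v$ over $X$, some $G\in|mH+J|$ satisfies $v(G)\le v(4H+J)$.
\item Each $x\in U$ lies on a curve $C$ with $H\cdot C<5\mult_xC$.
\end{enumerate}
\end{corollary}
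\begin{proof}
(1) The field generated by $H^0(H+J)$ contains the $t_j$ and the roots of all sections of $qH$. It therefore contains these sections, which generate $k(X)$ for large $q$.

(2) For large $q$, choose $qm-q\le s\le qm$ with $sH$ Cartier and free. Take $f\in H^0(sH)\subset H^0(qmH)$ with $v(f)=-s\,v(H)$. Since $v(t^\alpha)\ge-3q\,v(H)$, some root satisfies
\[
q\,v(f_\alpha)\le(3q-s)\,v(H)\le q(4-m)\,v(H).
\]
Take $G=\divi(f_\alpha)+mH+J$.

(3) Otherwise the Seshadri constant of $H$ at $x$ is at least $5$. Apply Serre vanishing on the blowup of $x$, separately to each residue of $q$ modulo the Cartier index of $H$. For large $q$, the sections of $K_X+qH$ then take all values modulo $\fm_x^{4q}$. The trace is surjective at $x$ and sends $\fm_x^{4q}$ into $\fm_x^2$. So $K_X+H\sim(d-1)L$ separates first-order jets at $x$. This contradicts the choice of $d$.
\end{proof}

For $x\in U$, let $Z_t(x)$ be the intersection of the supports of all effective $\Delta\simq H$ with $\mult_x\Delta\ge t$.

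\begin{lemma}\label{lem:prop}
Let $t\ge4$ and $y\in Z_t(x)\cap U$. If $\Delta\simq H$ is effective and $\nu=\mult_x\Delta\ge6t$, then $\mult_y\Delta\ge\nu/(6t)$.
\end{lemma}
\begin{proof}
Write $m\Delta=\divi(g)+mH$ and put $f=g^j$, where $j=\floor{6tq/(\nu m)}$. Since $jm\le q$, we have $f\in H^0(qH)$. For large $q$, each root is a section of $H+J$ of order greater than $5t$ at $x$. As $H+J\simq(5-1/d)H$, the definition of $Z_t(x)$ forces every root to vanish at $y$. Hence $jm\mult_y\Delta=\ord_yf\ge q$.
\end{proof}

\subsection{Curves and pencils}
Assume in this subsection that $k$ is uncountable and $X$ is $\eps$-lc, with $\eps\le1$ rational. Fix an integer $b>600/\eps$ and suppose $H^3>(12b)^3$. Counting jets gives, for each $x\in U$, an effective $\Delta\simq H$ with
\begin{equation}\label{eq:highmult}
\mult_x\Delta\ge\tfrac12(H^3)^{1/3}>6b.
\end{equation}
In particular $Z_b(x)\ne X$.

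Replace $X$ by a small $\Q$-factorialization. This changes neither $U$ nor the spaces of sections, and $L$ stays nef and big. By \ref{i:pic}, only countably many prime divisors $S$ have $h^0(S)=1$. Let $U'$ be the complement of their union in $U$.

\begin{lemma}\label{lem:curve}
If $Z_b(x)$ has dimension at most one at $x$ for every $x\in U'$, then $d<5$ and $\rho(X)>1$.
\end{lemma}
\begin{proof}
\emph{The fibration.} Call a curve $C$ \emph{small at $x$} if $H\cdot C<5\mult_xC$. Such a curve lies in $Z_5(x)$. Let $x\in U'$, let $C$ be small at $x$, and let $y\in C\cap U$. By Lemma~\ref{lem:prop}, multiplicity at least $b$ at $x$ forces multiplicity at least $b/30\ge5$ at $y$. Hence every curve small at $y$ lies in $Z_b(x)$. But $C$ is a component of $Z_b(x)$. So for all but finitely many $y\in C$, no other curve is small at $y$. By Corollary~\ref{cor:roots}(3), $C$ itself is small at these points. Taking $y$ smooth on $C$ gives $H\cdot C<5$.

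Since $k$ is uncountable, an irreducible family of distinct curves of degree less than $5$ covers a dense subset of $X$. A general point of a member meeting $U'$ lies on no other member. So the evaluation map is generically injective, hence purely inseparable, and the parameter space is a surface. A Frobenius power of its function field lies in $k(X)$. This defines a rational map from $X$ to a surface $Y$.

Resolve it by a log resolution $\pi:W\to X$, with $f:W\to Y$. Choose a dense open $Y^\circ$ over which $f$ is flat and every reduced fibre is the strict transform of a member $C_y$. We may assume that the exceptional primes of $\pi$ are finite over $Y^\circ$.

\emph{No exceptional prime dominates $Y$.} Suppose that $E$ does. Choose $y_1\in Y^\circ$ with $C_{y_1}$ meeting $U'$, a point of $E$ over $y_1$, and its image $z\in X$. The set $f(E\cap\pi^{-1}(z))$ contains a curve through $y_1$. For all but countably many points $y_2$ of that curve, $C_{y_2}$ also meets $U'$. Fix such a $y_2\ne y_1$ and points $x_j\in C_{y_j}\cap U'$.

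For suitable $m$, the members of $|mH|$ with multiplicity at least $bm$ at $x_j$ have base locus $Z_b(x_j)$. Their fixed divisor avoids $x_j$. Removing it leaves a system without fixed components. Its members have multiplicity at least $bm/30$ along $C_{y_j}$ and degree less than $5m$ on the curves $C_y$. Choose $N$ members of each system, no two of the $2N$ having a common component. Let $\Delta$ be their sum multiplied by $60/(bmN)$. It has multiplicity at least two along $C_{y_1}$ and $C_{y_2}$, so it is not klt along either curve.

For all but finitely many $y\in Y^\circ$, at most one chosen member contains $C_y$. The pullbacks of the others have multiplicity less than $5m$ at every point over $y$. The pullback of the remaining member has multiplicity bounded independently of $N$. Thus $\pi^*\Delta$ has multiplicity at most $600/b+O(1/N)<\eps$ over these $y$, for large $N$.

By \eqref{eq:mult}, the non-klt locus on $W$ meets only finitely many fibres over $Y^\circ$. Its intersection with $\pi^{-1}(z)$ has points over both $y_1$ and $y_2$, so it is disconnected. This contradicts \ref{i:conn}.

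A general $C_y$ therefore lies in the open set where $\pi$ is an isomorphism. Then $L\cdot C_y$ is a positive integer, so $d<5$. The curve is disjoint from a nonzero effective divisor coming from $Y$, so $\rho(X)>1$.
\end{proof}

\begin{lemma}\label{lem:pencil}
Suppose that $Z_b(x)$ contains a prime divisor $S$ through some $x\in U'$. If $H^3$ is large in terms of $\eps$, then $d$ is bounded in terms of $\eps$ and $\rho(X)>1$.
\end{lemma}
\begin{proof}
\emph{Step 1: the degree of $S$.} Put $\sigma=(6b)^3$. By Lemma~\ref{lem:prop}, a section of $mH$ of order at least $6bm$ at $x$ is a section of $m(H-S)$. Counting jets gives $\vol(H-S)\ge H^3-\sigma$. Let $P$ be the nef part of $H-S$ on a resolution. Then $\vol(H-S)=P^3\le H^2P\le H^2(H-S)$, and so
\[
H^2S\le\sigma.
\]
The divisor in \eqref{eq:highmult} has coefficient at least $(H^3)^{1/3}/(12b)$ along $S$. Write it as $(\divi(g)+mH)/m$ and take a nonzero root of $g^{\floor{q/m}}$. Lemma~\ref{lem:roots} gives
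\[
M\in|H+J|,\qquad M\ge\tau S,\qquad\tau=(H^3)^{1/3}/(12b)-2.
\]
We may assume $\tau\ge2$.

\emph{Step 2: base curves.} Since $x\in U'$, the prime $S$ moves in a pencil without fixed components. Let $\pi:Y\to X$ be the normalized graph of the pencil, and $F_0$ the generic fibre of $Y\to\PP^1$. A \emph{base curve} is a prime of $F_0$ whose closure $E$ is exceptional over $X$. We claim that
\begin{equation}\label{eq:base}
a_X(E)\le2\ord_ES.
\end{equation}
Since $Y$ is finite over $X\times\PP^1$, the image of $E$ is the product of a curve $\pi(E)$ with $\PP^1$. Take general members $S_1,S_2$. Their fibres in $Y$ lie in the non-klt locus of the crepant pullback of $(X,S_1+S_2)$. Over a general $z\in\pi(E)$, the first fibre meets $E$ at a point lying on no other component of the exceptional locus. By \ref{i:conn}, the non-klt locus contains a curve of $\pi^{-1}(z)$ through this point. These curves sweep out $E$, which proves \eqref{eq:base}.

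If there is no base curve, then $F_0$ is $\eps$-lc and $-K_{F_0}=L|_{F_0}$ is nef and big. Applying \ref{i:dp} to its anticanonical model gives $\sigma\ge d^2K_{F_0}^2\ge d^2/r^2$. In this case the pencil has no base points, so $\rho(X)>1$. From now on assume that a base curve exists.

\emph{Step 3: the bound on $d$.} Take a log resolution of $M$ over $Y$ on which $(t_1,t_2,t_3)$ defines a morphism to $\PP^3$. Let $F$ be its generic fibre over $\PP^1$, a regular surface over $k(\PP^1)$. Denote the pullbacks of $L,H,M$ to $F$ by the same letters. Let $B$ be the pullback of $S$ and $A$ that of a plane of $\PP^3$.

Write $K_F+\Lambda=-L$ for the pullback of $K_X$. Let $\Sigma$ be the reduced sum of the components of $M$ and the curves exceptional over $X$. Then $\Sigma-\Lambda\ge\eps\Sigma$. By \eqref{eq:base}, $\Sigma-\Lambda\le M$ on $F_0$. Since $M$ is nef and pulled back from $F_0$,
\begin{equation}\label{eq:budget}
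(K_F+\Sigma+3A)\cdot M\le(M+3H)\cdot M\le40\sigma.
\end{equation}

Run the $(K_F+\Sigma)$-MMP over $\PP^3$, obtaining $\mu:F\to F_1$. Write $K_F+\Sigma=\mu^*(K_{F_1}+\Sigma_1)+R$, with $R\ge0$ exceptional, and put $N=K_{F_1}+\Sigma_1+3A$. Let $C$ be a component of $\Sigma_1$. By adjunction, $(K_{F_1}+\Sigma_1)\cdot C$ is the degree of $K_C$ plus a divisor with standard coefficients. Over the field of constants of $C$, this degree is at least $-2$, and it is at least $1/42$ if positive. The degree of $A$ is a nonnegative integer. Hence either $N\cdot C\ge1/42$, or both $A$ and $K_{F_1}+\Sigma_1$ have degree zero on $C$. Call $C$ \emph{null} in the second case.

We have $N\cdot\mu_*M\le40\sigma$ by \eqref{eq:budget}, and $\mu_*M$ is supported on $\Sigma_1$. So $\ord_CM\le1680\sigma$ whenever $C$ is not null.

Put $c=\eps/(1680\sigma)$ and suppose that $cd\ge1$. Then $K_F+\Lambda+cM$ is nef. Consider
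\[
Q=\Sigma-\Lambda-cM-R=\mu^*(K_{F_1}+\Sigma_1)-(K_F+\Lambda+cM).
\]
The null curves and the $\mu$-exceptional curves are contracted by $A$, so their intersection matrix is negative definite. The divisor $Q$ has nonpositive degree on each of them. Its coefficients on all other curves are nonnegative, by the choice of $c$. Negativity gives $Q\ge0$. For a base curve $E$, this and \eqref{eq:base} yield
\[
c\ord_EM\le a_X(E)\le2\ord_ES\le(2/\tau)\ord_EM.
\]
Therefore $d<1/c$ once $\tau>2/c$.

\emph{Step 4: Picard number one.} Suppose $\rho(X)=1$ and $d<1/c$. Then $L\equiv\beta S$ with $\beta\ge c\tau/5$. Let $\Theta$ be the reduced sum of the curves of $F$ exceptional over $X$, multiplied by $1-\eps/2$. Run the $(K_F+\Theta)$-MMP over $F_0$ and keep the notation on the output.

By \eqref{eq:base}, $\Theta\le\Lambda+2B$ on $F_0$. Negativity gives the same inequality on the output. Since $\Lambda$ has coefficients at most $1-\eps$, every component of $B$ has coefficient at least $\eps/4$. Moreover
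\[
-(K+\Theta)\equiv(\beta-2)B+(\Lambda+2B-\Theta).
\]
For $\beta>2$, the $(K+\Theta)$-MMP therefore ends with an $(\eps/2)$-lc Mori fibre space. The big divisor $B$ has a horizontal component there. Applying \ref{i:dp} to the generic fibre gives $(\beta-2)\eps/4\le r(\eps/2)^2$. This is impossible for large $\tau$.
\end{proof}

\subsection{The volume bound}

\begin{theorem}\label{th:vol}
For every $\eps$-lc Fano threefold in characteristic $p>5$, the volume $H^3=d^3L^3$ is bounded in terms of $\eps$.
\end{theorem}
\begin{proof}
We may extend $k$ to an uncountable field. By Lemmas~\ref{lem:curve} and~\ref{lem:pencil}, the theorem holds for $\Q$-factorial threefolds of Picard number one. In general these lemmas bound either $H^3$ or $d$, so it suffices to bound $L^3$.

Suppose $L^3$ is large and put $e=\eps/2$. A small multiple of $L$ has an effective representative of multiplicity greater than three at a smooth point. Scaling it down gives $\Delta\simq\alpha L$, with $\alpha$ small, such that $(X,\Delta)$ is $e$-lc and $a_{X,\Delta}(E)=e$ for some prime $E$. Then $\ord_E\Delta\ge e$.

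Let $\mu:Y\to X$ be a $\Q$-factorial model extracting $E$, or a small one if $E$ lies on $X$. The crepant boundary $\Delta_Y$ is effective, and
\[
-K_Y\simq\Delta_Y+(1-\alpha)\mu^*L,\qquad \mu^*L\simq(e/\alpha)E+E',\quad E'\ge0.
\]
So $Y$ is of Fano type, and $\Delta_Y$ has an $(e/2)$-lc completion. A $(-E)$-MMP ends with an $(e/2)$-lc Mori fibre space $Y'\to Z$ on which $E$ is relatively ample. If $\dim Z>0$, then \ref{i:dp} bounds $(1-\alpha)e/\alpha$, which is absurd for small $\alpha$. Thus $\rho(Y')=1$. The inequality $(-K_{Y'})^3\ge(1-\alpha)^3L^3$ now bounds $L^3$.
\end{proof}

\section{Boundedness of weak log Fano threefolds}\label{s:bab}
We fix a rational $\eps$ and argue with sequences, often omitting the index.

\subsection{Bounded models and thresholds}

\begin{lemma}\label{lem:model}
Let $X_i$ be klt Fano threefolds with effective ample Weil divisors $M_i$. Suppose that $|M_i|$ is birational and $M_i^3$ is bounded. Then there is a smooth projective threefold $W$ over $k_\infty$, with a reduced SNC divisor $\Sigma$ and a very ample divisor $A_1$, such that for almost all $i$:
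\begin{enumerate}[label=\textup{(\arabic*)}]
\item $W_i$ is birational to $X_i$, and the free part of $|M_i|$ is the spread of a free divisor $A$ on $W$;
\item $\Sigma_i$ contains each prime of $W_i$ that lies in $M_i$ or is exceptional over $X_i$;
\item the trace of $M_i$ on $W_i$ has bounded degree with respect to $A_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a log resolution $\tilde X$ of $M$ on which the free part $A$ descends. Let $\tilde\Sigma$ be the reduced sum of the exceptional primes and the components of $M$. The image $X'$ of $|A|$ is nondegenerate of degree at most $M^3$.

Run the $(K+\tilde\Sigma/2)$-MMP over $X'$. On the output, $N=K+\tilde\Sigma/2+7A$ is nef by the length of extremal rays. The Jacobian of a general projection to $\PP^3$ shows that $K+4A$ is effective. Thus
\[
\tfrac32\,\tilde\Sigma\cdot A^2\le3N\cdot A^2\le(N+A)^3\le\vol(K_X+9M)\le9^3M^3.
\]
So $X'$ and the divisorial image of $\tilde\Sigma$ have bounded degree. Let $W$ be a log resolution of their limit. Let $\Sigma$ consist of its exceptional primes and the preimage of the limit divisor. This gives (1) and (2).

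Choose $c$ with $cA-A_1$ linearly equivalent to an effective divisor. On a common resolution all three of $A,A_1,M$ are nef, so $A_1^2M\le c^2A^2M\le c^2M^3$.
\end{proof}

\begin{proposition}\label{pr:lct}
There is $\theta=\theta(\eps)>0$ such that $(X,\theta P)$ is lc for every $\eps$-lc Fano threefold $X$ and every effective $P\simq H$.
\end{proposition}
\begin{proof}
Otherwise there is a sequence in which the thresholds $t$ of $P$ tend to zero. We may assume that $d\to\infty$ or that $d$ is constant. In both cases we use a model $W$ from Lemma~\ref{lem:model} and write $K_W+\Lambda$ for the trace of $K_X$. Then $\Lambda$ is supported on $\Sigma$ and $\Lambda\le(1-\eps)\Sigma$.

Suppose $d\to\infty$. Take $M=H+J$, which is allowed by Corollary~\ref{cor:roots}(1) and Theorem~\ref{th:vol}. The trace $P_W$ has bounded degree, hence bounded multiplicities. By \eqref{eq:mult}, $(W,\Lambda+\theta P_W)$ is sub-klt for a fixed $\theta>0$. For large $d$ the divisor $K_X+\theta P$ is nef. Negativity then makes $(X,\theta P)$ klt, a contradiction.

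Suppose $d$ is constant, so that $td<1$. Apply Theorem~\ref{th:lift} on a small $\Q$-factorialization, with $B=tP$ and $T=0$. It gives a complement $\Delta$ of fixed index $n$ that shares an lc place $v$ with $tP$. Take $M=H+J+n\Delta$. The crepant boundary of $\Delta$ on $W$ is at most $\Sigma$, so $v$ is monomial along a stratum. We may assume that the stratum is independent of $i$. Write $v_w$ for its monomial valuation with weights $w$, so that $v=v_{w_0}$.

\emph{A Lipschitz bound.} If $G\ge0$ has bounded degree on $W$, then $w\mapsto v_w(G)$ has a bounded Lipschitz constant. To see this, choose on the limit \'etale coordinates $x_1,x_2,x_3$ at the generic point of the stratum, including local equations of the components of $\Sigma$. Let $g$ be a local equation of a component $G_0$ of $G$ through that point. The image of $G_0$ in affine space is a hypersurface $h=0$ of degree $O(\deg G_0)$, and $g$ divides $h(x)$. The function $v_w(h(x))$ is a minimum of linear forms with coefficients in $[0,\deg h]$. It is the sum of $v_w(g)$ and $v_w(h(x)/g)$, both of which are nondecreasing in each weight. So $v_w(g)$ has Lipschitz constant at most $\deg h$ in each weight.

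\emph{Approximation.} Take a general $\Xi\simq L$, so that $(X,\Xi)$ is $(\eps/2)$-lc. It is crepant to $(W,\Lambda+\Xi_W)$. The degrees of $\Xi_W$ and $\Lambda\simq-K_W-\Xi_W$ are bounded. Since $\Lambda\le\Sigma$, the coefficients of $\Lambda$ are bounded too. Therefore
\[
\phi(w)=\textstyle\sum_jw_j-v_w(\Lambda)-v_w(\Xi_W)
\]
is homogeneous and has a uniform Lipschitz constant $C$ for the maximum norm. At a nonzero integral weight it is a positive multiple of a log discrepancy of $(X,\Xi)$, so it is at least $\eps/2$.

Fix an integer $Q\ge\max\{2,4C/\eps\}$. If $\|w\|=1$, Dirichlet's theorem gives $1\le j\le Q^3$ and an integral weight $u\ne0$ with $\|jw-u\|\le1/Q$. Then $j\phi(w)\ge\eps/4$. Hence
\[
\frac{\eps}{4Q^3}\|w_0\|\le\phi(w_0)\le a_X(v)=t\,v(P)\le t\,v(P_W)\le tC'\|w_0\|,
\]
where $C'$ is the uniform Lipschitz constant for $P_W$. This contradicts $t\to0$.
\end{proof}

\subsection{Fano threefolds}

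\begin{theorem}\label{th:fano}
There is an integer $s=s(\eps)$ such that $-sK_X$ is very ample, of bounded degree, for every $\eps$-lc Fano threefold $X$ in characteristic $p>5$.
\end{theorem}
\begin{proof}
Take $\theta$ rational and put $c=\theta/16$. Choose $m$ with $cm\ge5$ and set $M=mH+J$. For a prime $v$ over $X$, let $\beta(v)$ be the least order of a member of $|M|$. By Corollary~\ref{cor:roots}(2) and Proposition~\ref{pr:lct},
\[
c\beta(v)\le c\,v(4H+J)\le\tfrac12a_X(v).
\]
So $\gamma(v)=1-a_X(v)+c\beta(v)$ is at most $1-\eps/2$.

Given a sequence of such threefolds, apply Lemma~\ref{lem:model} to $M$. Let $\Gamma_0$ be the divisor on $W_i$ with coefficients $\gamma(v)$. It is supported on $\Sigma$, and $K_W+\Gamma_0+cA$ represents the trace of the ample divisor $K_X+cM$. By negativity, $a_{W,\Gamma_0}(v)\le1-\gamma(v)$. This is at most one for a prime on $X$. By \eqref{eq:toroidal}, after finitely many fixed blowups of strata we may assume that every prime of $X_i$ lies on $W_i$.

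Obtain $\Gamma$ from $\Gamma_0$ by giving coefficient $1-\eps/2$ to each prime exceptional over $X$. The other coefficients lie in $c\Z\cap[0,1)$. There are finitely many possibilities, so $\Gamma$ is defined on the limit. Put $D=K_W+\Gamma+cA$. Pulling back and pushing forward sections gives
\[
H^0(W_i,jD_i)=H^0(X_i,j(K_{X_i}+cM_i))
\]
for all $j$ clearing the fixed denominators. For these $j$, the divisor $j(K_X+cM)$ is linearly equivalent to $j(J+cJ+(cm-4)H)\ge jH$. The spaces above thus have dimension at least $\binom{j+3}{3}$. So $D$ is big on the limit.

By \ref{i:gen}, $D$ is the log divisor of a klt pair, so it has an ample model. On a common resolution, $D$ is the pullback of an ample divisor plus an effective exceptional divisor. This description spreads, so the ample model spreads to $X_i$.

Hence a fixed multiple of $K_X+cM$ is very ample of fixed degree for almost all $i$. It is linearly equivalent to $s_iL$ for an integer $s_i>0$. Since $L\cdot(s_iL)^2$ is a positive integer, $s_i$ is at most that degree. The sequence was arbitrary, so the multiple and the degree are uniformly bounded. Take a common multiple.
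\end{proof}

\subsection{Weak models}

\begin{lemma}\label{lem:spec}
Let $Y$ be a $\Q$-factorial threefold of Fano type over $k_\infty$. For almost all $i$, every big rational divisor class on $Y_i$ is the spread of a class on $Y$. Any class with big spread is big, and its ample model spreads to the ample model on $Y_i$. Only finitely many models occur.
\end{lemma}
\begin{proof}
Spread a resolution of $Y$ and a basis of its rational Picard group. The $2$-adic Betti numbers are preserved, and the basis stays numerically independent. By \ref{i:pic} it remains a basis. Pushing forward shows that all rational classes on $Y_i$ come from $Y$.

Since $Y$ is a Mori dream space, its effective cone is a finite union of relatively open rational simplicial cones with the following description \cite[Proposition~1.11]{HK}. Each has a birational contraction $Y\dashrightarrow Y'$ and a contraction $Y'\to Z$. On a common resolution, each generator of the cone is the pullback of a semiample class on $Z$ plus an effective divisor exceptional over $Y'$. The sum of these semiample classes is ample.

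These finitely many data spread. So for each class in the cone, the ample model of its spread is $Z_i$. In particular, a class on the boundary of the effective cone has non-big spread. Every non-big class reaches that boundary after adding a nonnegative multiple of a fixed ample class. It therefore has non-big spread too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:bab}]
Take a small $\Q$-factorialization $X'$ of $X$. Kodaira's lemma and rational approximation give an $(\eps/2)$-lc rational log Fano boundary on it. A general completion is $(\eps/4)$-lc. The ample model $V$ of $-K_{X'}$ is therefore an $(\eps/4)$-lc Fano threefold. By negativity, $a_V(v)\le1$ for every prime $v$ on $X$.

Consider a sequence $X_i$. By Theorem~\ref{th:fano}, the $V_i$ embedded by $-sK$ have a normal limit $V_\infty$. Both $sK+\cO(1)$ and its negative have sections on the limit, so $V_\infty$ is Fano. Spreading a log resolution shows that it is $(\eps/4)$-lc. By \eqref{eq:toroidal}, the exceptional primes of log discrepancy at most one over $V_i$ are the spreads of those over $V_\infty$.

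Extract these primes by a $\Q$-factorial model $Y\to V_\infty$. The crepant boundary is effective and klt, so $Y$ is of Fano type. Every prime of $X_i$ lies on $Y_i$. Thus $X_i$ is the ample model of the trace on $Y_i$ of an ample divisor. By Lemma~\ref{lem:spec}, almost all $X_i$ are spreads of one birational contraction $X_\infty$ of $Y$. They have very ample divisors of a fixed degree.

The sequence was arbitrary, so every $X$ in the theorem has a very ample divisor of degree bounded in terms of $\eps$. Such varieties form a family of finite type over $\Z$ \cite{Kle}. Restrict it to $\Z[1/30]$.
\end{proof}

\begin{corollary}\label{cor:nonvan}
Given $\eps$ and $n_0$, there is a multiple $n$ of $n_0$ with the following property. Let $X$ be as in Theorem~\ref{th:bab}, and let $B\ge0$ have $n_0B$ integral. If $(X,B)$ has a completion, then $|-n(K_X+B)|\ne\varnothing$.
\end{corollary}
\begin{proof}
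Otherwise choose $(X_i,B_i)$ for which $n=i!\,n_0$ fails. By the preceding proof, the $X_i$ have a limit of Fano type. The degree of $B_i$ is at most that of $-K_{X_i}$, so the $B_i$ also have a limit $B$. On a small $\Q$-factorialization of the limit, Lemma~\ref{lem:spec} shows that $-(K+B)$ plus any ample rational class is big. So $-(K+B)$ is pseudo-effective, and a multiple has a section. This section spreads, a contradiction.
\end{proof}

\section{Boundedness of complements}\label{s:comp}

\begin{lemma}\label{lem:round}
For each rational DCC set $I\subset[0,1]$ there is a rational $0<\eta<1$ with the following property for all $p>5$. Let $Y$ be a $\Q$-factorial threefold of Fano type, and let $T$ have coefficients in $I$, with $\floor T\ne0$. If $(1-\eta)T$ has an lc completion, then so does $T$.
\end{lemma}
\begin{proof}
Enlarge $I$ to contain $1$ and the coefficients arising by adjunction. Take $\eta_0<1$ from \ref{i:acc}. First let $\eta\le\eta_0$ be arbitrary, and let $\Psi$ be an lc completion of $(1-\eta)T$.

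Run an MMP for $-(K_Y+T)$. The boundary $\Psi$ stays crepant, so $T$ is lc on every model by \ref{i:acc}(1). No component of $\floor T$ is contracted, since it would acquire negative log discrepancy. If the MMP ends with a nef divisor, a general completion there pulls back to one on $Y$.

Otherwise it ends with a Mori fibre space $W\to Z$ on which $K_W+T$ is relatively ample. Comparison with $\Psi$ gives $K_W+(1-u)T\equiv_Z0$ for some $0<u\le\eta$. By \ref{i:acc}(2) on the generic fibre, $Z$ is a point. Let $S$ be a component of $\floor T$.

Suppose that $S$ has coefficient one in $\Psi$. Then $K_W+S+(1-u')(T-S)\equiv0$ for some $0<u'\le\eta$. On the normalization of $S$, the different of this boundary lies between $1-u'$ times the different of $T$ and the different of $T$. By \ref{i:acc}(2) the two differents agree, which contradicts ampleness. Thus the lemma holds with $\eta=\eta_0$ whenever $\floor T$ and $\floor\Psi$ share a component.

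In general, choose rational $\eta,\delta>0$ with $\eta+\delta\le\eta_0$ and $\delta^3\eta_0>27\eta^2$. Adjunction to $S$ and \ref{i:acc}(3) give $\eta_0\le u^2T^2S\le\eta^2T^3$. Hence some effective $P\simq\delta T$ has multiplicity greater than three at a smooth point. Let $\lambda<1$ be the threshold of $P$ for the klt boundary $(1-\eta-\delta)T$. The boundary $(1-\eta-\delta)T+\lambda P$ has anti-nef log divisor. It therefore has an lc completion $\Psi'$, which is not klt.

On a dlt modification of $\Psi'$, raise the coefficients of $T$ to one along $\floor{\Psi'}$. The case just proved gives a completion of this boundary. Its pushforward completes $T$ on $W$. This is impossible because $K_W+T$ is ample.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:comp}]
We may assume that $X$ is $\Q$-factorial. Take $\eta$ from Lemma~\ref{lem:round} for $\Phi(R)$. The set $I=(\Phi(R)\cap[0,1-\eta])\cup\{1\}$ is finite. A general completion of $(X,B)$ is lc.

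Suppose first that every lc completion is $\eta$-lc. By interpolation, every completion is then $\eta$-lc. In particular $B$ has coefficients in $I$. Averaging a completion with a klt log Fano boundary shows that $X$ satisfies Theorem~\ref{th:bab} for $\eta/2$. Corollary~\ref{cor:nonvan} gives $G\in|-n(K_X+B)|$ for a fixed $n$. The completion $B+G/n$ is the required complement.

Suppose next that $a_{X,\Psi}(E)<\eta$ for some lc completion $\Psi$ and some prime $E$. Extract $E$ if necessary. Let $T$ have coefficient one on $E$ and on the components of $B$ with coefficient greater than $1-\eta$, and let it agree with $B$ elsewhere. Its coefficients lie in $I$, and $\Psi\ge(1-\eta)T$. By Lemma~\ref{lem:round}, $T$ has an lc completion. An MMP for $-(K+T)$ therefore ends with an lc pair $(Y,T)$ having $\floor T\ne0$ and $N=-(K_Y+T)$ nef. It suffices to complement this pair.

If $N$ is big, apply Theorem~\ref{th:lift} with $B=T$. If $N$ has numerical dimension one or two, apply \ref{i:comp} to its semiample contraction.

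It remains to treat $N\simq0$. No prime $E'$ has log discrepancy $a\in(0,\eta)$ for $(Y,T)$. Such a prime would be exceptional, by the choice of $I$. After extracting it, Lemma~\ref{lem:round} would give a completion of $T+E'$. This is impossible because $K+T+E'\simq aE'$.

Pass to a dlt modification. Its lc centres meet the smooth locus, so the underlying threefold is $\eta$-lc. A $K$-MMP gives an $\eta$-lc Mori fibre space $W\to Z$, and $T$ stays crepant. If $\dim Z>0$, apply \ref{i:comp}. If $Z$ is a point, apply Corollary~\ref{cor:nonvan} to the Fano threefold $W$. Since $K_W+T\equiv0$, in either case a fixed multiple of $K_W+T$ is principal. The same multiple is principal on $Y$, so $T$ is its own complement.

Take a common multiple of the indices, and take $p_0(R)$ from \ref{i:comp}. A complement is a completion, so it is klt when $(X,B)$ is exceptional.
\end{proof}

\end{document}
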